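\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem,style=remark]{remark}
\declaretheorem[name=Theorem]{mainthm}
\renewcommand{\themainthm}{\Alph{mainthm}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\eps}{\varepsilon}

\title[Slopes of Hodge bundles]{Slopes of Hodge bundles, and an Arakelov inequality without singular fibres}
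\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the smallest Harder--Narasimhan slope of the Hodge bundle of a simple abelian variety over the function field of a complex curve is at least a fixed multiple of its height, up to a term linear in the genus of the curve. The constants depend only on the dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given an abelian variety \(A\) of dimension \(g\) over the function field of a smooth projective complex curve \(B\) of genus \(b\), the invariant one-forms on its N\'eron model make up a vector bundle \(\sE_A\) on \(B\), the Hodge bundle. If \(A\) is the Jacobian of the generic fibre of a fibred surface \(f\colon S\to B\), this is \(f_*\omega_{S/B}\). We write
\[
h(A)=\deg\sE_A,\qquad
\mu(A)=\min\left\{\frac{\deg Q}{\operatorname{rk}Q}\;\middle|\;\sE_A\twoheadrightarrow Q,\ Q\neq 0\text{ locally free}\right\}
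\]
for the height and the smallest Harder--Narasimhan slope, and \(s(A)\) for the number of points of bad reduction. By work of Griffiths and Fujita \cite{Gri70,Fuj78a}, \(\mu(A)\ge0\). By work of Arakelov, Faltings and Deligne \cite{Ara71,Fal83,Del87}, a non-constant semistable \(A\) satisfies
\[
h(A)\le \frac g2\bigl(2b-2+s(A)\bigr).
\]
These results are recalled in Section \ref{sec:hodge}.

For the pluricanonical direct images \(f_*\omega_{S/B}^{\otimes m}\) with \(m\ge2\), much more than semipositivity is true. Esnault and Viehweg \cite{EV90} show that the smallest slope is at least a constant times the degree, where the constant depends only on \(m\) and the genus of the fibres. This fails for \(m=1\), since a factor of \(A\) of small height contributes a summand of small slope. It even fails for simple \(A\). Indeed, Fujita \cite{Fuj78b} splits the Hodge bundle into an ample and a unitary flat summand, and Catanese and Dettweiler \cite{CD17} show that the flat summand need not come from an isotrivial factor.

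This leaves the problem of how positive the Hodge bundle is. Its slopes govern Xiao's method for slope inequalities \cite{Xia87} and the canonical maps of fibred surfaces \cite{Bea79,MP21}, and their arithmetic counterparts enter Bost's treatment of the period theorem \cite{Bos96}. They are known for Shimura curves with maximal Higgs field \cite{VZ04} and for many Teichm\"uller curves \cite{YZ13}, and their partial sums are bounded by sums of Lyapunov exponents \cite{EKMZ18}. For general \(A\), however, we know of no lower bound for \(\mu(A)\) in the literature which grows with \(h(A)\). We prove such a bound (Section \ref{sec:slopes}). Simplicity is always meant over \(\C(B)\), and no polarization is fixed.

\begin{restatable}{mainthm}{thmA}\label{thm:A}
For every \(g\ge1\) and \(\eps>0\) there is a constant \(C\) such that, for every curve \(B\) of genus \(b\) and every simple abelian variety \(A\) of dimension \(g\) over \(\C(B)\),
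\[
h(A)\le(1+\eps)\,g\max(b-1,0)+C\mu(A).
\]
\end{restatable}

Thus the theorem of Esnault and Viehweg holds for simple abelian varieties over curves of genus \(0\) or \(1\). In higher genus a term linear in \(b\) is necessary (Remark \ref{rem:genus}). For arbitrary \(A\), the theorem determines every slope of \(\sE_A\) from the heights of the simple factors of \(A\), up to a bounded factor and the genus term (Corollary \ref{cor:slopes}).

Theorem \ref{thm:A} has the shape of the Arakelov inequality, with \(\mu(A)\) in place of the number of singular fibres. It follows from a comparison of these two quantities in which the genus does not appear. This is the main step, and its proof occupies Section \ref{sec:bad}.

\begin{restatable}{mainthm}{thmB}\label{thm:B}
For every \(g\ge1\) and \(\eps>0\) there is a constant \(C\) such that, for every curve \(B\) and every simple abelian variety \(A\) of dimension \(g\) over \(\C(B)\),
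\[
s(A)\le\eps\,h(A)+C\mu(A).
\]
\end{restatable}

Here is an outline of the argument. After adding a level structure, a quotient \(Q\) of \(\sE_A\) defines a curve in a Grassmann bundle over the moduli space of abelian varieties. By noetherian induction, as in the uniform height inequalities of \cite{DGH21}, we need only treat curves which meet a suitable open subset of a given subvariety \(Y\) of this bundle. The universal quotient has nef first Chern class \(q\). If \(q\) is big on \(Y\), the estimate is immediate. In general it is not big, and its curvature vanishes along a foliation on whose leaves the quotient splits off as a flat summand. These leaves need not be algebraic.

We do not try to describe the leaves. Instead, we look at each subvariety \(\Sigma\subset Y\) along which bad reduction can occur. If the numerical dimension of \(q\) drops on \(\Sigma\), then a general curve of small \(q\)-degree seldom meets \(\Sigma\), by a volume estimate in the style of Nakayama \cite{Nak04}. If it does not drop, then many leaves run into \(\Sigma\), and the local monodromy preserves all their flat summands at once. In that case the monodromy either contributes a definite amount to \(\deg Q\), or acts trivially on a non-zero \emph{rational} local subsystem. When \(A\) is simple, Deligne's semisimplicity theorem shows that the last possibility means good reduction.

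In Section \ref{sec:canonical} we deduce that canonical forms on a fibre of a fibred surface can fail to extend to the surface only because of factors of the Jacobian of bounded height. The noetherian induction makes all our constants ineffective.

\section{Preliminaries}

All varieties are defined over \(\C\). By a VHS we mean a polarized rational variation of Hodge structure of type \(\{(1,0),(0,1)\}\).

\subsection{Hodge bundles and heights}\label{sec:hodge}

Let \(A\) be an abelian variety of dimension \(g\) over \(\C(B)\). The first cohomology groups of its fibres form a VHS \(\V_A\) on the locus of good reduction. We collect the standard facts that we need.

\begin{proposition}\label{prop:neron}
Let \(\pi\colon B'\to B\) be a Galois cover of degree \(d\) with group \(\Gamma\), and let \(A'\) be the base change of \(A\).
\begin{enumerate}
\item \(A\) has good, respectively semistable, reduction at a point if and only if the local monodromy of \(\V_A\) there is trivial, respectively unipotent. If \(A\) is semistable, then \(\sE_A\) is the canonical extension of \(F^1\V_A\).
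\item There is a \(\Gamma\)-equivariant inclusion \(\sE_{A'}\subset\pi^*\sE_A\), and
\[
0\le d\,h(A)-h(A')\le d\,g\,s(A).
\]
\item \(\sE_A\) is nef and depends only on the isogeny class of \(A\). It takes products to direct sums.
\item If \(A\) is the Jacobian of the generic fibre of a fibration \(f\colon S\to B\) of a smooth projective surface, then \(\sE_A\cong f_*\omega_{S/B}\).
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), see \cite{SGA7} and \cite[Chapter VI]{FC90}. By \cite[Theorem 4.2]{Edi92} we have \(\sE_A^\vee=(\pi_*\sE_{A'}^\vee)^\Gamma\). Hence the cokernel of \(\pi^*\sE_A^\vee\to\sE_{A'}^\vee\) is supported over the points of bad reduction, and over each of them it is killed by a local parameter of \(B\). This gives (2). Nefness follows from (2) and the semistable case. An isogeny extends to N\'eron models and has an inverse up to a non-zero integer, so it induces an isomorphism of Hodge bundles. Finally, (1) and the formula for \(\sE_A^\vee\) say that \(\sE_A\) is the upper canonical extension of \(F^1\V_A\), so (4) is \cite[Theorem 2.6]{Kol86}.
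\end{proof}

Adjoining the \(3\)-torsion of \(A\) gives a Galois cover of \(B\) which is \'etale over the locus of good reduction, and over which \(A\) becomes semistable \cite[Proposition 4.7]{SGA7}.

\begin{theorem}[{\cite[Lemme 3.2]{Del87}}]\label{thm:arakelov}
If \(A\) is semistable, then \(h(A)\le\frac g2\max\bigl(2b-2+s(A),0\bigr)\).
\end{theorem}

\subsection{Variations of Hodge structure and quotients of Hodge bundles}\label{sec:vhs}

\begin{theorem}[{\cite[Section 4]{Del71}}]\label{thm:semisimple}
The local system underlying a VHS on a smooth quasi-projective variety is semisimple, and its isotypic components are sub-VHS. In particular, if \(A\) is simple, then the local system \(\V_A\) is isotypic.
\end{theorem}

The second assertion holds because the algebra of flat endomorphisms carries a Hodge structure compatible with multiplication, so that its central idempotents have type \((0,0)\). The third holds because sub-VHS of \(\V_A\) correspond to isogeny factors of \(A\).

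We use the following notation until the end of Section \ref{sec:numdim}, and again in Section \ref{sec:bad}. Let \(Y\) be a smooth projective variety of dimension \(n\), let \(D\) be a simple normal crossings divisor, and let \(Y^0=Y\setminus D\). Let \(\V\) be a VHS on \(Y^0\) with polarization \(\psi\) and unipotent local monodromy. The canonical extension \(\sE\) of \(F^1\V\) is a nef vector bundle on \(Y\) \cite[Theorem 17]{Kaw81}, and it commutes with pullback. Fix an exact sequence of vector bundles
\[
0\to\sK\to\sE\to\sQ\to0
\]
with \(\sQ\) of rank \(k>0\), and put \(q=c_1(\sQ)\). This class is nef.

Over \(Y^0\), let \(W\subset\sE\) be the orthogonal complement of \(\sK\) for the Hodge metric. It is a real analytic subbundle which maps isomorphically to \(\sQ\), and so gives \(\sQ\) a metric. Let \(\omega\) be the first Chern form of this metric. In a flat local trivialization, \(y\mapsto W_y\) is a real analytic map to the Grassmannian of a fixed vector space. The next lemma is a form of Griffiths' curvature formula \cite{Gri70}.

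\begin{lemma}\label{lem:curvature}
The form \(\omega\) is semipositive, and the differential of \(y\mapsto W_y\) vanishes on the kernel of \(\omega\).
\end{lemma}

\begin{proof}
Let \(\theta\) be the Higgs field, and \(\beta\) the second fundamental form of \(\sK\subset\sE\). For a tangent vector \(\xi\) of type \((1,0)\), the hermitian form associated with \(\omega\) takes, up to a positive constant, the value
\[
\|\theta_\xi|_W\|^2+\|\beta_\xi\|^2.
\]
Let \(w\) be a smooth local section of \(W\). Since \(\sK\) and \(\sE\) are holomorphic subbundles, the Gauss--Manin connection satisfies \(\nabla_\xi w\equiv\theta_\xi w\) and \(\nabla_{\bar\xi}w\equiv-\beta_\xi^*w\) modulo \(W\). Both vanish if \(\xi\) is in the kernel of \(\omega\).
\end{proof}

Let \(\V_{\sQ}\subset\V\) be the smallest rational local subsystem whose complexification contains \(W\). It is non-zero.

\begin{lemma}\label{lem:span}
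On any ball \(O\subset Y^0\), the stalk of \(\V_{\sQ}\) is the smallest rational subspace whose complexification contains \(W_y\) for all \(y\in O\).
\end{lemma}

\begin{proof}
Lift \(O\) to the universal cover of \(Y^0\). By real analyticity, a subspace which contains \(W_y\) for all \(y\in O\) contains \(W_y\) for all \(y\) in the universal cover. The smallest rational subspace with the latter property is invariant under monodromy.
\end{proof}

We need two facts about degenerations. Choose a smooth metric on \(\mathcal O_Y(D)\) for which \(L=-\log|s_D|^2\ge2\), where \(s_D\) is the canonical section.

\begin{theorem}[{\cite{Sch73,CKS86}}]\label{thm:schmid}\leavevmode
\begin{enumerate}
\item The Hodge metric lies between \(c^{-1}L^{-c}\) and \(cL^c\) times a smooth metric on \(\sE\), for some \(c>0\).
\item If \(N\) is the logarithm of the monodromy around a component of \(D\), then \(N^2=0\), and \(\psi(N\,\cdot\,,\cdot\,)\) is a semidefinite symmetric form with kernel \(\ker N\).
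\end{enumerate}
\end{theorem}

\subsection{Numerical dimension}\label{sec:numdim}

Fix an ample divisor \(H\) on \(Y\). For an irreducible closed subvariety \(\Sigma\subset Y\) of dimension \(m\), the numerical dimension of \(q\) on \(\Sigma\) is
\[
\nu(\Sigma)=\max\{j\mid q^j\cdot H^{m-j}\cdot\Sigma>0\}.
\]
These intersection numbers are positive exactly for \(0\le j\le\nu(\Sigma)\). The numerical dimension of a nef class is independent of \(H\), and is unchanged by surjective pullback. We call \(\Sigma\) \emph{thin} if \(\nu(\Sigma)<\nu(Y)\).

The form \(\omega\) computes these numbers in spite of its singularities. Statements of this kind go back to \cite{CKS86,Kol87}; we include a proof of the version we use.

\begin{lemma}\label{lem:mass}
Suppose \(\Sigma\) is smooth of dimension \(m\) and not contained in \(D\). For smooth closed real \((1,1)\)-forms \(\alpha_1,\dots,\alpha_{m-j}\) on \(\Sigma\),
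\[
\int_{\Sigma\setminus D}\omega^j\wedge\alpha_1\wedge\dots\wedge\alpha_{m-j}
=(q|_\Sigma)^j\cdot[\alpha_1]\cdots[\alpha_{m-j}],
\]
and the integral converges absolutely. In particular, \(\nu(\Sigma)\) is the maximal rank of \(\omega|_{\Sigma\setminus D}\).
\end{lemma}

\begin{proof}
By polarization, it is enough to prove \(\int_{\Sigma\setminus D}(\omega+\kappa)^m=(q|_\Sigma+[\kappa])^m\) for every K\"ahler form \(\kappa\) on \(\Sigma\). Choose a K\"ahler form \(\eta\) in the class \(q|_\Sigma+[\kappa]\). By Theorem \ref{thm:schmid}(1), we have \(\omega+\kappa=\eta+dd^c\varphi\) outside \(D\), where \(|\varphi|\le c\log L\) for some \(c>0\). This growth condition implies that \(\varphi\) extends to an \(\eta\)-plurisubharmonic function on \(\Sigma\).

For \(r\ge1\), consider the Monge--Amp\`ere measure
\[
\sigma_r=\bigl(\eta+dd^c\max(\varphi,-r)\bigr)^m
\]
of Bedford and Taylor \cite{BT82}. It has total mass \([\eta]^m\), gives no mass to \(D\), and agrees with \((\omega+\kappa)^m\) on the open set \(\{\varphi>-r\}\setminus D\). Since \(-L\) is quasi-plurisubharmonic, the Chern--Levine--Nirenberg inequality \cite{GZ05} bounds \(\int L\,\sigma_r\) by a polynomial in \(r\). But \(L\ge e^{r/c}\) on \(\{\varphi\le-r\}\). So the \(\sigma_r\)-mass of this set tends to zero, and we conclude by letting \(r\to\infty\).
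\end{proof}

The following estimate is of the type used by Nakayama \cite[Chapter V]{Nak04} to compare notions of numerical dimension.

\begin{lemma}\label{lem:thin}
Let \(\Sigma\subset Y\) be smooth and thin, and let \(\delta>0\). There are a constant \(C\) and a proper closed subset \(Y'\subset Y\) such that
\[
\#\phi^{-1}(\Sigma)\le\delta\deg\phi^*H+C\deg\phi^*q
\]
for every morphism \(\phi\) from a smooth projective curve to \(Y\) whose image is not contained in \(Y'\).
\end{lemma}

\begin{proof}
Put \(\nu=\nu(Y)\). Let \(\tilde Y\) be the blow-up of \(Y\) along \(\Sigma\), and let the smooth divisor \(E\) be the preimage of \(\Sigma\). We keep the notation \(q\) and \(H\) for the pullbacks. Choose a divisor \(M\) such that \(M\) and \(M+E\) are very ample. Since \(\Sigma\) is thin, \(q^j\cdot M^{n-1-j}\cdot E=0\) for \(j\ge\nu\).

Fix a rational number \(a>0\). For rational \(t>0\), put \(P_t=q+tM\), which is ample, and \(u=t/a\). If \(\ell\) is sufficiently divisible and \(0\le j<\ell u\), then \(\ell uM+jE\) is base point free, so
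\[
h^0(E,\ell P_t-jE)\le h^0\bigl(E,\ell(P_t+uM)\bigr).
\]
Summing over \(j\) and letting \(\ell\to\infty\) gives
\[
\vol(P_t-uE)\ge P_t^n-n\,u\,(P_t+uM)^{n-1}\cdot E.
\]
The first term on the right is at least a positive constant times \(t^{n-\nu}\), while the second is \(O(t^{n-\nu+1})\) as \(t\to0\). Hence \(u^{-1}q+aM-E\) is big for small \(t\).

Choose \(c>0\) such that \(cH-M\) is big, and take \(a<\delta/c\). Then \(u^{-1}q+\delta H-E\) is represented by an effective \(\Q\)-divisor. Let \(Y'\) be the union of \(\Sigma\) and the image of this divisor. A curve as in the statement lifts to \(\tilde Y\), and the degree of \(E\) on the lift is at least \(\#\phi^{-1}(\Sigma)\).
\end{proof}

\section{Slopes of Hodge bundles}\label{sec:slopes}

In this section we derive the bounds on slopes, granting Theorem \ref{thm:B}. For convenience we repeat both statements.

\thmB*

\thmA*

\begin{corollary}\label{cor:slopes}
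For every \(g\ge1\) and \(\eps>0\) there is a constant \(C\) with the following property. Let \(A\) be any abelian variety of dimension \(g\) over \(\C(B)\), isogenous to a product \(\prod A_j\) of simple ones. Let \(h_1\ge\dots\ge h_g\) be the heights \(h(A_j)\), each repeated \(\dim A_j\) times. Let \(\mu_1\ge\dots\ge\mu_g\) be the Harder--Narasimhan slopes of \(\sE_A\), with multiplicity. Then for every \(i\),
\[
\mu_i\le h_i\le(1+\eps)\,g\max(b-1,0)+C\mu_i.
\]
\end{corollary}

\begin{proof}
The slopes of \(\sE_A\) are those of its summands \(\sE_{A_j}\). Since \(\sE_{A_j}\) is nef, its slopes lie between \(\mu(A_j)\) and \(h(A_j)\). By Theorem \ref{thm:A}, both inequalities hold when each slope of \(\sE_{A_j}\) is matched with \(h(A_j)\). They continue to hold when the two lists are sorted.
\end{proof}

\begin{remark}\label{rem:genus}
The examples of \cite{CD17} have a flat summand with infinite monodromy. After a base change, their Jacobians therefore have a semistable, geometrically simple factor \(A\) with \(h(A)>0\) and \(\mu(A)=0\). The base has genus at least \(2\) by Theorem \ref{thm:A}. Along its \'etale covers, \(\mu\) remains zero while \(h\) is proportional to \(b-1\). So the genus term in Theorem \ref{thm:A} cannot be replaced by one of smaller order.
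\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let \(B'\to B\) be the cover obtained by adjoining the \(3\)-torsion of \(A\). Let \(d\) be its degree and \(b'\) the genus of \(B'\). The Riemann--Hurwitz formula gives
\[
2b'-2+s(A')\le d\bigl(2b-2+s(A)\bigr).
\]
By Proposition \ref{prop:neron}(2) and Theorem \ref{thm:arakelov},
\[
h(A)\le\frac{h(A')}d+g\,s(A)\le g\max(b-1,0)+\frac{3g}2\,s(A).
\]
Define \(\delta>0\) by \(1-3g\delta/2=(1+\eps)^{-1}\). Theorem \ref{thm:B} gives \(s(A)\le\delta h(A)+C\mu(A)\). Substituting this and solving for \(h(A)\) proves the theorem.
\end{proof}

\section{Counting points of bad reduction}\label{sec:bad}

We now prove Theorem \ref{thm:B}, using the notation of Sections \ref{sec:vhs} and \ref{sec:numdim}. Once a level structure has been added, bad reduction has two sources: the boundary divisor, and the fixed loci of the finite group which permutes the level structures. We treat them in turn.

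\subsection{Unipotent monodromy}

\begin{proposition}\label{prop:unipotent}
Let \(\Delta\) be a component of \(D\) around which \(\V_{\sQ}\) has non-trivial monodromy. Then \(\Delta\) is thin.
\end{proposition}

\begin{proof}
Put \(\nu=\nu(Y)\). If \(\nu=n\), every divisor is thin, so assume \(\nu<n\). Let \(\kappa\) be a K\"ahler form in the class of \(H\). By Lemma \ref{lem:mass}, the form \(\omega\) has rank at most \(\nu\) everywhere, and
\[
T=\omega^\nu\wedge\kappa^{n-\nu-1}
\]
is a closed positive form of finite mass on \(Y^0\). We have to show that \(q^\nu\cdot H^{n-\nu-1}\cdot\Delta=0\). We do this by exhausting \(T\), near \(\Delta\), by closed currents whose supports avoid \(\Delta\).

\medskip\noindent\emph{Step 1: A function which is constant along the kernel of \(\omega\).}\smallskip

The logarithm \(N\) of the monodromy around \(\Delta\) commutes with the local monodromy group at every point of \(\Delta\). It is therefore a single-valued flat section of \(\End\V\) on \(\Omega^0=\Omega\setminus D\), for some connected open neighbourhood \(\Omega\) of \(\Delta\). For \(y\in\Omega^0\), choose an orthonormal basis \(w_1,\dots,w_k\) of \(W_y\) and put
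\[
\rho(y)=\pm\sum_{j=1}^k\psi(Nw_j,\bar w_j),
\]
with the sign for which the form in Theorem \ref{thm:schmid}(2) is non-negative. Then \(\rho\) is a non-negative real analytic function, and \(\rho(y)=0\) if and only if \(NW_y=0\). Since \(\ker N\) is rational, the hypothesis and Lemma \ref{lem:span} show that \(\rho\) is not identically zero. Hence \(\rho>0\) almost everywhere.

On \(F^1\V\) the Hodge metric is the restriction of a flat hermitian form. So in a flat trivialization, \(\rho(y)\) depends only on the subspace \(W_y\). By Lemma \ref{lem:curvature}, \(d\rho\) vanishes on the kernel of \(\omega\). This gives \(d\rho\wedge\omega^\nu=0\) at points where \(\omega\) has rank \(\nu\). At all other points \(\omega^\nu=0\). Thus
\begin{equation}\label{eq:closed}
d\rho\wedge T=0.
\end{equation}

\medskip\noindent\emph{Step 2: The function \(\rho\) tends to zero uniformly along \(\Delta\).}\smallskip

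We have \(\rho\le k\|N\|\), where \(\|\cdot\|\) is the operator norm for the Hodge metric. Near a point of \(\Delta\), choose a polydisc with coordinates adapted to \(D\) in which \(\Delta=\{z_1=0\}\). Fixing the other coordinates gives a punctured disc in \(Y^0\). Its universal cover maps holomorphically to the Siegel upper half space.

By the Schwarz lemma, the monodromy \(1+N\) moves the period point by a distance \(O(1/|\log|z_1||)\), with a constant that depends only on the rank of \(\V\). Hence \(\|1+N\|\le1+O(1/|\log|z_1||)\). Since \(N^2=0\), we also have \(\|1+N\|\ge1+\|N\|/2\). Therefore \(\rho=O(1/|\log|z_1||)\), uniformly in the other coordinates.

\medskip\noindent\emph{Step 3: Vanishing of the intersection number.}\smallskip

Let \(\chi\colon\mathbb R\to[0,1]\) be smooth, equal to \(0\) on \((-\infty,1]\) and to \(1\) on \([2,\infty)\). For \(r>0\), put \(T_r=\chi(r\rho)\,T\). This is a positive form of finite mass on \(\Omega^0\), and it is closed by \eqref{eq:closed}. By the Skoda--El Mir theorem \cite[Theorem III.2.3]{Dem12}, its extension by zero is a closed current on \(\Omega\). By Step 2, this current vanishes on a neighbourhood of \(\Delta\).

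Choose a smooth metric on \(\mathcal O_Y(\Delta)\) for which the canonical section satisfies \(|s_\Delta|=1\) outside a compact subset of \(\Omega\). Let \(\alpha\) be its Chern form, so that \(\alpha=-dd^c\log|s_\Delta|^2\) outside \(\Delta\). On a neighbourhood of the support of \(T_r\), the function \(\log|s_\Delta|^2\) agrees with a smooth function with compact support in \(\Omega\). Since \(T_r\) is closed, \(\int T_r\wedge\alpha=0\).

Now let \(r\to\infty\). As \(\rho>0\) almost everywhere, dominated convergence and Lemma \ref{lem:mass} give
\[
0=\int_{Y^0}T\wedge\alpha=q^\nu\cdot H^{n-\nu-1}\cdot\Delta.\qedhere
\]
\end{proof}

Let \(D^1\) be the union of the components of \(D\) around which \(\V_{\sQ}\) has non-trivial monodromy, and put \(Y^1=Y\setminus D^1\). Then \(\V_{\sQ}\) extends to a local system on \(Y^1\), which we denote by the same symbol.

\subsection{Finite monodromy}

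Suppose now that a finite group acts on \((Y,D)\), not necessarily faithfully, and that the action lifts to the VHS \(\V\) and to the quotient \(\sQ\). Then \(Y^1\) is invariant and \(\V_{\sQ}\) is equivariant.

\begin{proposition}\label{prop:finite}
Let \(\gamma\) be an element of the group, and let \(\Sigma\) be a connected component of its fixed locus. Suppose that \(\Sigma\) is not thin, and that \(\gamma\) acts trivially on the fibre of \(\sQ\) at a point \(y\in\Sigma\cap Y^1\). Then \(\gamma\) acts trivially on the stalk of \(\V_{\sQ}\) at \(y\).
\end{proposition}

\begin{proof}
We first reduce to the case \(D=D^1\). Let \(\U\subset\V\) consist of the invariants of the kernel of \(\pi_1(Y^0)\to\pi_1(Y^1)\). It contains \(\V_{\sQ}\). By Theorem \ref{thm:semisimple} it is a sum of isotypic components, hence a sub-VHS, and \(\V=\U\oplus\U^\perp\). Since \(F^1\U^\perp\) is orthogonal to \(W\), it lies in \(\sK\). Canonical extensions respect direct sums, so \(\sQ\) is a quotient of the canonical extension of \(F^1\U\), with the same \(W\) and \(\omega\). Finally, \(\U\) has trivial monodromy around the components of \(D\) not in \(D^1\), so it extends to a VHS on \(Y^1\) \cite{Sch73}. We may therefore replace \((\V,D)\) by \((\U,D^1)\).

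The variety \(\Sigma\) is smooth and connected, and \(\gamma\) has finite order. So \(\gamma\) acts trivially on all of \(\sQ|_\Sigma\), and it is enough to prove the conclusion at one point of \(\Sigma\setminus D\). By Lemma \ref{lem:mass}, applied to \(\Sigma\) and to \(Y\), we can choose this point \(y\) so that both \(\omega|_\Sigma\) and \(\omega\) have constant rank \(\nu(Y)\) near \(y\).

Since \(\omega\) is closed, its kernel defines a foliation near \(y\). The equality of the two ranks means that
\[
T_yY=T_y\Sigma+\ker\omega_y.
\]
Hence every point \(z\) near \(y\) lies on a local leaf through some point \(z'\in\Sigma\).

Trivialize \(\V\) near \(y\). Along \(\Sigma\), the element \(\gamma\) acts by a constant rational matrix. It preserves \(W_{z'}\), which is equivariantly isomorphic to the fibre of \(\sQ\) at \(z'\). So this matrix fixes \(W_{z'}\) pointwise. By Lemma \ref{lem:curvature} we have \(W_z=W_{z'}\). Thus the matrix fixes \(W_z\) pointwise for all \(z\) near \(y\), and we conclude by Lemma \ref{lem:span}.
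\end{proof}

\subsection{Induction over the moduli space}

We can now prove a more precise form of Theorem \ref{thm:B}.

\begin{theorem}\label{thm:precise}
For all integers \(1\le k\le g\) and every \(\eps>0\) there is a constant \(C\) with the following property. Let \(B\) be a curve, and let \(A\) be a principally polarized abelian variety of dimension \(g\) over \(\C(B)\) whose local system \(\V_A\) is isotypic. Then every locally free quotient \(Q\) of \(\sE_A\) of rank \(k\) satisfies
\[
s(A)\le\eps\,h(A)+C\deg Q.
\]
\end{theorem}

\begin{proof}\leavevmode

\medskip\noindent\emph{Step 1: Reduction to general curves on one variety.}\smallskip

Let \(\mathcal A\) be the fine moduli space of principally polarized abelian varieties of dimension \(g\) with a symplectic level \(3\) structure. Let \(P\to\mathcal A\) be the Grassmann bundle of rank \(k\) quotients of the Hodge bundle. The group \(G=\mathrm{Sp}_{2g}(\mathbb F_3)\) acts on \(\mathcal A\), on the universal family, and on \(P\).

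Given \((B,A,Q)\), let \(\pi\colon B'\to B\) be the cover obtained by adjoining the \(3\)-torsion of \(A\). A choice of level structure on \(A'\) identifies the Galois group with a subgroup \(\Gamma\subset G\), and gives a \(\Gamma\)-equivariant rational map \(B'\dashrightarrow P\). Call the image of the generic point of \(B'\) the classifying point.

By noetherian induction, it suffices to do the following for each irreducible closed \(Z\subset P\): find a dense open subset \(Z^\circ\subset Z\) and a constant \(C\) such that the inequality holds whenever the classifying point lies in \(Z^\circ\).

Let \(G_Z\) be the stabilizer of \(Z\). Choose a smooth dense \(G_Z\)-invariant open subset \(Y^0\subset Z\) which is disjoint from \(\gamma Z\) for all \(\gamma\notin G_Z\). The universal family gives a \(G_Z\)-equivariant VHS \(\V\) on \(Y^0\). Choose an equivariant smooth projective compactification \(Y\) of \(Y^0\) with simple normal crossings boundary \(D\). The local monodromy is unipotent because of the level structure. After further equivariant blow-ups in the boundary, the tautological quotient extends to a locally free quotient \(\sQ\) of \(\sE\). We are then in the situation of the two preceding subsections.

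Put \(\lambda=c_1(\sE)\). The Chern form of the Hodge bundle is positive on \(\mathcal A\), and \(\omega\) is positive on the fibres of \(P\to\mathcal A\). So their sum is positive on \(Y^0\). By Lemma \ref{lem:mass}, applied to the quotient \(\sE\oplus\sQ\) of \(\sE\oplus\sE\), the nef class \(\lambda+q\) is big. Fix \(c>0\) such that \(c(\lambda+q)-H\) is represented by an effective \(\Q\)-divisor \(R\).

Let \(\mathcal T\) be the finite set consisting of the components of \(D^1\), together with the thin components of the fixed loci of elements of \(G_Z\). All its members are smooth, and they are thin by Proposition \ref{prop:unipotent}. Apply Lemma \ref{lem:thin} to each of them with a sufficiently small \(\delta\), and remove from \(Y^0\) the resulting closed subsets and the support of \(R\). We obtain a dense open subset \(Z^\circ\subset Y^0\) and a constant \(C_1>0\) such that
\begin{equation}\label{eq:thin}
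\sum_{\Sigma\in\mathcal T}\#\phi^{-1}(\Sigma)\le\frac{\eps}{|G|}\deg\phi^*\lambda+C_1\deg\phi^*q
\end{equation}
for every morphism \(\phi\) from a smooth projective curve to \(Y\) whose image meets \(Z^\circ\).

\medskip\noindent\emph{Step 2: Locating the bad reduction.}\smallskip

Suppose that the classifying point of \((B,A,Q)\) lies in \(Z^\circ\). Then \(\Gamma\subset G_Z\) by the choice of \(Y^0\), and we have a \(\Gamma\)-equivariant morphism \(\phi\colon B'\to Y\). For each \(v\in B\), choose a point \(v'\in B'\) over \(v\) and a generator \(\gamma_v\) of its stabilizer. Then \(\gamma_v\) fixes \(y_v=\phi(v')\). Define
\begin{align*}
S_1&=\{v\mid y_v\text{ lies on a member of }\mathcal T\},\\
S_2&=\{v\mid\gamma_v\text{ acts non-trivially on the fibre of }\sQ\text{ at }y_v\}.
\end{align*}
We claim that \(A\) has good reduction at every \(v\notin S_1\cup S_2\).

Over a dense open subset of \(B\), the equivariant local system \(\phi^{-1}\V_{\sQ}\) descends to a non-zero local subsystem \(\V'\subset\V_A\). As \(y_v\in Y^1\), the local monodromy group of \(\V'\) at \(v\) is generated by the action of \(\gamma_v\) on the stalk of \(\V_{\sQ}\) at \(y_v\). The component of the fixed locus of \(\gamma_v\) through \(y_v\) is not thin, because \(v\notin S_1\). Since also \(v\notin S_2\), Proposition \ref{prop:finite} shows that this action is trivial.

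Now \(\V_A\) is isotypic, so it embeds in a direct sum of copies of \(\V'\). It therefore has trivial monodromy at \(v\) as well, and the claim follows from Proposition \ref{prop:neron}(1).

\medskip\noindent\emph{Step 3: Counting.}\smallskip

By Proposition \ref{prop:neron}, we have an equivariant inclusion \(\phi^*\sE=\sE_{A'}\subset\pi^*\sE_A\). Since \(Q\) is torsion-free, it induces an equivariant inclusion \(\phi^*\sQ\subset\pi^*Q\) of bundles of rank \(k\). The stabilizer of \(v'\) acts trivially on the fibre of \(\pi^*Q\) at \(v'\). So for \(v\in S_2\), this inclusion is not an isomorphism at \(v'\). Hence
\[
\deg\phi^*\lambda\le|G|\,h(A),\qquad \deg\phi^*q+\#S_2\le|G|\deg Q.
\]
Since \(\deg\phi^*q\ge0\), Step 2 and \eqref{eq:thin} give
\[
s(A)\le\#S_1+\#S_2\le\eps\,h(A)+(C_1+1)\,|G|\deg Q.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Zarhin's trick \cite{Zar85}, \(A^8\) is isogenous to a principally polarized abelian variety \(\tilde A\). It satisfies \(s(\tilde A)=s(A)\) and \(\sE_{\tilde A}\cong\sE_A^{\oplus8}\). Its local system is isotypic by Theorem \ref{thm:semisimple}. Let \(Q\) be a locally free quotient of \(\sE_A\) of slope \(\mu(A)\). Then \(Q\) is a quotient of \(\sE_{\tilde A}\), and \(\deg Q\le g\mu(A)\). Apply Theorem \ref{thm:precise} in dimension \(8g\), with \(\eps/8\) in place of \(\eps\), and take the largest of the constants for \(1\le k\le g\).
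\end{proof}

\subsection{Canonical maps of fibred surfaces}\label{sec:canonical}

Beauville \cite{Bea79} gave examples of surfaces with arbitrarily large geometric genus whose canonical map contracts the fibres of a fibration of fixed genus. So canonical forms on a fibre need not extend, however large the invariants of the surface are. Theorem \ref{thm:A} identifies the cause in all genera.

\begin{theorem}
For every \(g\ge2\) and \(\eps>0\) there is a constant \(C\) with the following property. Let \(f\colon S\to B\) be a fibration of a smooth projective surface in curves of genus \(g\), and let \(J\) be the Jacobian of the generic fibre. Let \(J_0\) be the product, with multiplicities, of the simple factors of \(J\) of height at most \((1+\eps)g\max(b-1,0)+C\).
\begin{enumerate}
\item For every smooth fibre \(F\), the cokernel of \(H^0(S,\omega_S)\to H^0(F,\omega_F)\) has dimension at most \(\dim J_0\).
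\item If \(J_0=0\), then the canonical map of \(S\) has degree \(2\) when the general fibre is hyperelliptic, and is birational otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:neron}, we have \(f_*\omega_S\cong\bigoplus_j\sE_{A_j}\otimes\omega_B\), where the \(A_j\) are the simple factors of \(J\). By Theorem \ref{thm:A}, we can choose \(C\) so that \(\mu(A_j)>2\) for every factor \(A_j\) not occurring in \(J_0\). For such a factor and any \(x,x'\in B\), Serre duality gives
\[
H^1\bigl(B,\sE_{A_j}\otimes\omega_B(-x-x')\bigr)\cong\Hom\bigl(\sE_{A_j},\mathcal O_B(x+x')\bigr)^\vee=0.
\]
In particular \(\sE_{A_j}\otimes\omega_B\) is globally generated, which proves (1).

If \(J_0=0\), then \(H^0(S,\omega_S)\) surjects onto \(H^0(F,\omega_F)\oplus H^0(F',\omega_{F'})\) for any two distinct smooth fibres \(F\) and \(F'\). So the canonical map of \(S\) sends them to disjoint curves, and restricts to the canonical map on each. This proves (2).
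\end{proof}

Since \(h(J)=\chi(\mathcal O_S)-(g-1)(b-1)\), part (2) applies whenever \(J\) is simple and \(\chi(\mathcal O_S)\) is large in terms of \(g\) and \(b\). The theorem does not decide which canonical degrees occur with unbounded geometric genus when \(J_0\ne0\); for that question see \cite{MP21,MPP26}.

\end{document}
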